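\documentclass{amsart}

\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{tikz-cd}
\usepackage[unicode]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rem}[equation]{Remark}
\setlist[enumerate,1]{label=\textup{(\alph*)}}

\newcommand{\nc}{\newcommand}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\triv}{triv}
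\DeclareMathOperator{\infl}{infl}
\DeclareMathOperator{\coind}{coind}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\id}{id}
\nc{\Sp}{\mathrm{Sp}}
\nc{\MU}{\mathrm{MU}}
\nc{\CC}{\mathscr{C}}
\nc{\TT}{\mathscr{T}}
\nc{\PP}{\mathscr{P}}
\nc{\QQ}{\mathscr{Q}}
\nc{\bbZ}{\mathbb{Z}}
\nc{\bbQ}{\mathbb{Q}}
\nc{\bbN}{\mathbb{N}}
\nc{\bbT}{\mathbb{T}}
\nc{\bbE}{\mathbb{E}}
\nc{\Sphere}{\mathbb{S}}
\nc{\HZ}{\mathrm{H}\bbZ}
\nc{\HQ}{\mathrm{H}\bbQ}
\nc{\HFp}{\mathrm{H}\mathbb{F}_p}
\nc{\unit}{\mathbf{1}}
\nc{\con}{\mathrm{con}}
\nc{\Op}{\mathrm{O}^p}
\nc{\spz}{\rightsquigarrow}
\nc{\phigeom}[1]{\widetilde{\Phi}^{#1}}

\begin{document}

\title[Equivariant spectra with arbitrary coefficients]{The spectrum of equivariant spectra with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Balmer spectrum of the category of genuine $G$-spectra with coefficients in $\CC$, for every compact Lie group $G$ and every rigidly-compactly generated symmetric monoidal stable $\infty$-category $\CC$. The answer is given in terms of the closed subgroups of $G$, the spectrum of $\CC$, and the chromatic heights of its points. For finite groups and integral coefficients it is the theorem of Patchkoria, Sanders and Wimmer on derived Mackey functors. For coefficients in spectra it classifies the thick tensor-ideals of finite $G$-spectra for all compact Lie groups, extending recent results for finite groups. In general the spectrum is not the fibre product that these two cases suggest: that formula fails for Morava $E$-theory and the quaternion group. Our main tool is a descent theorem, which says that complex bordism detects the vanishing of Tate constructions on compact objects.
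\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

Equivariant stable homotopy theory can be done with coefficients. Given a compact Lie group $G$ and a rigidly-compactly generated symmetric monoidal stable $\infty$-category $\CC$, one can form the category $\CC_G:=\CC\otimes\Sp^G$ of genuine $G$-objects in~$\CC$. If $\CC$ consists of the modules over a commutative ring spectrum $\bbE$, then $\CC_G$ consists of the modules over the $G$-spectrum $\triv_G(\bbE)$. For finite $G$ these are the spectral Mackey functors with values in $\bbE$-modules, and for $\bbE=\HZ$ they are Kaledin's derived Mackey functors. It is natural to ask how the tensor triangular geometry of $\CC_G$ is assembled from that of $\CC$ and from the subgroups of $G$.

Patchkoria, Sanders and Wimmer \cite{PSW22} answered this question for finite $G$ and $\bbE=\HZ$. Barthel, Heard and Sanders \cite{BHS23} found the points of the spectrum for finite $G$ and any $\bbE$, but left the topology open. For finite $G$ and $\bbE=\Sphere$, the points were found in \cite{BS17}. The topology in that case was determined for abelian groups in \cite{BHN19}, for certain nonabelian $2$-groups in \cite{KL24}, and for all finite groups in recent preprints of OpenAI \cite{OAI26} and of Burklund, Hausmann, Levy and Meier \cite{BHLM26}. For compact Lie groups and $\bbE=\Sphere$, Barthel, Greenlees and Hausmann \cite{BGH20} determined the topology when $G$ is abelian, and for general $G$ away from a finite set of primes.

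In this paper we will compute $\Spc(\CC_G^c)$ for all $G$ and all $\CC$. There is no noetherian or other hypothesis on the coefficients. The points are the pairs $(H,x)$ consisting of a conjugacy class of closed subgroups and a point of $\Spc(\CC^c)$, and the constructible topology is the product topology. What remains is to say when $(H,x)$ specializes to $(K,y)$. Every point of $\Spc(\CC^c)$ has a chromatic height, given by its image in the spectrum of finite spectra. Suppose that $y$ has finite height and lies over the prime $p$. We will see that $(H,x)$ specializes to $(K,y)$ if and only if, after conjugating $K$, there are chains
\[
H=H_0\trianglerighteq H_1\trianglerighteq\cdots\trianglerighteq H_s=K
\qquad\text{and}\qquad
x=x_0\spz x_1\spz\cdots\spz x_s=y
\]
in which each $H_{i-1}/H_i$ is abelian and $\pi_0(H_{i-1}/H_i)$ is a $p$-group of rank at most $\hgt(x_i)-\hgt(x_{i-1})$. If $y$ has infinite height, the condition is that $x$ specializes to $y$ and that $K$ is conjugate to a $p$-subcotoral subgroup of $H$ (Definition~\ref{def:subcotoral}).

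The description of the space is given in Theorem~\ref{thm:points} and Theorem~\ref{thm:topology}, and the classification of thick tensor-ideals in Theorem~\ref{thm:classification}. Taking $\CC=\Sp$ settles the remaining nonabelian compact Lie groups (Corollary~\ref{cor:spectra} and Corollary~\ref{cor:types}).

In the examples cited above, $\Spc(\CC_G^c)$ is the fibre product of $\Spc(\CC^c)$ and $\Spc((\Sp^G)^c)$ over $\Spc(\Sp^c)$. For a finite group $G$, this holds for all coefficients exactly when the Sylow subgroups of $G$ are abelian (Corollary~\ref{cor:pullback}). The following diagram shows what goes wrong for the quaternion group and the Morava $E$-theory with $\pi_0=\bbZ_2[[u_1]]$:
\[
\begin{tikzcd}[row sep=small,column sep=large]
\text{height }2 & \bigl(1,(2,u_1)\bigr) & \\
\text{height }1 & \bigl(C_4,(2)\bigr) \ar[u] & \\
\text{height }0 & \bigl(Q_8,(0)\bigr) \ar[u] \ar[r] & \bigl(Q_8,(u_1)\bigr) \ar[uul,dashed,"\times" description]
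\end{tikzcd}
\]
The solid arrows are specializations. The dashed one is predicted by the fibre product but does not exist. A nonabelian group must be descended in at least two steps, and there is no point of height one between $(u_1)$ and $(2,u_1)$.

\begin{center}
$\ast\ast\ast$
\end{center}

Our strategy goes back to \cite{BS17} and \cite[Proposition~2.29]{PSW22}: the closure of a point is connected, so it cannot be split by the vanishing of a Tate construction. Balmer and Sanders \cite{BS25} developed this observation into their Tate Intermediate Value Theorem, and \cite{OAI26} applies the same observation to the completion at a subgroup. The difficulty is that the Tate constructions that arise involve the telescopic spheres, about which little is known. With complex oriented coefficients they are easy to control, by the methods of \cite{HKR00,MNN19,BHN19}.

We bridge this gap in Theorem~\ref{thm:descent}. It says that, in any $p$-local coefficient category, a compact object splits along a closed subset with quasi-compact complement as soon as it splits after tensoring with $\MU$. The proof plays the subexponential growth of the skeleta of $\MU$ against the exponential size of certain projective representations of symmetric groups. Idempotents of this kind were introduced into stable homotopy theory by Jeff Smith (see \cite[Appendix~C]{Rav92}) and into chromatic fixed point theory by Kuhn and Lloyd \cite{KL24}. Descent along $\Sphere\to\MU$ and reduction to abelian subquotients are also central to \cite{BHLM26}, where the descent comes from a forthcoming theorem of Burklund. We use neither that theorem nor the results of \cite{OAI26,BHLM26}. In particular we obtain an independent proof of their classification of thick tensor-ideals.

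\begin{center}
$\ast\ast\ast$
\end{center}

Section~\ref{sec:computation} computes the spectrum from a list of properties. The formal properties are checked in Section~\ref{sec:construction}. The descent theorem is proved in Section~\ref{sec:descent}, and the calculations with Morava $E$-theory are made in Section~\ref{sec:borel}.

\section{Computation of the spectrum}\label{sec:computation}

By a \emph{coefficient category} we mean a compactly generated, presentably symmetric monoidal stable $\infty$-category $\TT$ whose compact objects are exactly the dualizable ones. A \emph{geometric functor} is a colimit-preserving symmetric monoidal functor. We write $[-,-]$ for the internal hom and $z^\vee$ for the dual, and we regard spectra as objects of $\TT$ through the unique geometric functor $\Sp\to\TT$. For points of $\Spc(\TT^c)$ we write $\PP\spz\QQ$ if $\QQ$ lies in the closure of $\PP$, that is, if $\QQ\subseteq\PP$. A Thomason subset $Y$ has an idempotent triangle $e_Y\to\unit\to f_Y$, and the finite localization $f_Y\otimes\TT$ is a coefficient category whose spectrum is the complement of $Y$. Geometric functors take these idempotents to those of the preimage of $Y$ \cite[Proposition~5.11]{BS17}.

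For a commutative algebra $R$ in $\TT$, let $\Supp(R)$ be the image of the map $\Spc(\Mod_R(\TT)^c)\to\Spc(\TT^c)$. It is closed in the constructible topology. For $z\in\TT^c$ we have
\begin{equation}\label{eq:supp}
R\otimes f_Y\otimes z=0\quad\Longleftrightarrow\quad\Supp(R)\cap\supp(z)\subseteq Y,
\end{equation}
since both sides say that the compact $R$-module $R\otimes z$ is supported on the preimage of $Y$.

At a prime $p$, let $K(n)$ be Morava $K$-theory, with $K(0)=\HQ$ and $K(\infty)=\HFp$. Let $E_n$ be Morava $E$-theory, with $E_0=\HQ$, and let $F(n)$ be a finite $p$-local spectrum of type $n$, with $F(0)=\Sphere_{(p)}$. We use the nilpotence theorem \cite{DHS88,HS98} in the following form: a $p$-local ring spectrum vanishes if it is $\MU$-acyclic, or if it is $K(n)$-acyclic for all $0\le n\le\infty$. By \cite{HS98}, the image in $\Spc(\Sp^c)$ of a point $x\in\Spc(\TT^c)$ is the kernel of some $K(n)$ at some prime $p$. We say that $x$ has \emph{height} $\hgt(x)=n$ and \emph{lies over} $p$. A point of height zero lies over every prime. If $\TT$ is $p$-local, then $\supp F(n)$ consists of the points of height $\ge n$, and $L_n^f\Sphere$ is the idempotent of the localization onto the points of height $\le n$.

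Throughout, $\CC$ is a coefficient category, $X:=\Spc(\CC^c)$, and $G$ is a compact Lie group. Subgroups are closed, $K\le_GH$ means that $K$ is conjugate to a subgroup of $H$, and $\Sub(G)$ is the compact space of subgroups with the Hausdorff metric. The \emph{rank} of a finite abelian group is its minimal number of generators. The computation rests on the following properties, of which the first five are formal.

\begin{enumerate}[label=(\Alph*)]
\item\label{it:adj}
There is a coefficient category $\CC_G$, equal to $\CC$ when $G=1$, and a geometric functor $\Sp^G\to\CC_G$, which we omit from the notation. Its right adjoint $U$ is lax symmetric monoidal and satisfies $U(Z\otimes t)\cong Z\otimes Ut$ and $U[Z,t]\cong[Z,Ut]$ for all $Z\in\Sp^G$. For $z\in\CC^c$ we write $\End(z):=U(z^\vee\otimes z)$.

\item\label{it:phi}
There are geometric functors $\res^G_H\colon\CC_G\to\CC_H$, $\triv_G\colon\CC\to\CC_G$ and $\Phi^H\colon\CC_G\to\CC$, as well as $\phigeom{N}\colon\CC_G\to\CC_{G/N}$ for $N\trianglelefteq G$. They extend the usual functors on equivariant spectra and commute with $U$. The functor $\Phi^H$ depends only on the conjugacy class of $H$ and is compatible with restriction. We have $\Phi^H\circ\triv_G\cong\id$ and $\Phi^{H/N}\circ\phigeom{N}\cong\Phi^H$ for $N\le H$. The functor $\phigeom{N}$ is the finite localization that kills the objects $G/L_+$ with $L\not\supseteq N$.

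\item\label{it:conservative}
The functors $\Phi^H$, for $H\le G$, are jointly conservative on $\CC_G$.

\item\label{it:loc}
A finite localization $\CC\to\CC'$ induces a finite localization $\CC_G\to\CC'_G$, compatibly with the functors $\Phi^H$.

\item\label{it:coind}
Let $H,K\le G$ and $t\in\Sp^H$. If $\Phi^{K'}t=0$ for every $G$-conjugate $K'$ of $K$ contained in $H$, then $\Phi^K\coind_H^Gt=0$.

\item\label{it:ivt}
Let $\TT$ be a $p$-local coefficient category all of whose points have height at most $n<\infty$, and let $Y$ be the support of a compact object. If $\PP\notin Y$ specializes to a point of $Y$, then $\PP$ specializes to a point of $\Supp([e_Y,E_n])\smallsetminus Y$.

\item\label{it:vanishing}
Let $0\le m\le n<\infty$ and $H,K\le G$. Let $R$ be a commutative $\triv_G(E_n)$-algebra in $\Sp^G$ such that $[Z,R]=0$ whenever $\Phi^KZ=0$. If $F(m)\otimes\Phi^HR\neq0$, then some conjugate $K'$ of $K$ is normal in $H$, the quotient $H/K'$ is abelian, and $\pi_0(H/K')$ is a $p$-group of rank at most $n-m$.

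\item\label{it:nonvanishing}
For a spectrum $M$, put $\tau_G(M):=\Phi^G[EG_+,\triv_GM]$. Then $\tau_{C_p}(\HFp)\ne0$, and $\tau_{\bbT}(K(n))\neq0$ for the circle group $\bbT$ and $n<\infty$. If $A$ is a finite abelian $p$-group of rank $r$ with $1\le r\le n$, and $D$ is a $K(n)$-local associative $E_n$-algebra with $\tau_A(D)=0$, then $L^f_{n-r}D=0$.
\end{enumerate}

\begin{Rem}
These properties are proved in Sections~\ref{sec:construction}--\ref{sec:borel}, independently of the results of this section. Note that $U$ detects whether an algebra vanishes, since an algebra is zero as soon as its unit is.
\end{Rem}

\begin{Not}
For $H\le G$ and $x\in X$, let $\PP(H,x)=\PP_G(H,x):=(\Phi^H)^{-1}(x)$, a point of $\Spc(\CC_G^c)$. For $K\le G$, let $f_K:=\widetilde{E}\mathcal F$, where $\mathcal F$ is the family of subgroups that contain no conjugate of $K$. This is the idempotent of the finite localization that kills the $G/L_+$ with $L\in\mathcal F$. The object $\Phi^L(f_K\otimes G/K_+)$ vanishes unless $L$ is conjugate to $K$, and in that case it has $\unit$ as a retract. So by \ref{it:conservative}, for all $t\in\CC_G$,
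\begin{equation}\label{eq:isolate}
f_K\otimes G/K_+\otimes t=0\quad\Longleftrightarrow\quad\Phi^Kt=0.
\end{equation}
\end{Not}

\begin{Rem}
We begin with the points and the constructible topology. The next two results are known for $\CC=\Sp$ by \cite{BGH20}, and the description of the points is known for finite groups and module categories by \cite{BHS23}.
\end{Rem}

\begin{Lem}\label{lem:locally-constant}
For $t\in\CC_G^c$, the isomorphism class of $\Phi^Ht$ is a locally constant function of $H\in\Sub(G)$.
\end{Lem}

\begin{proof}
Let $K_i\to H$ be a convergent sequence. By the Montgomery--Zippin theorem \cite[Corollary~II.5.6]{Bre72}, there are elements $g_i\to1$ that conjugate $K_i$ into $H$ for large $i$. The conjugates still converge to $H$, so after restricting we may assume that $H=G$. The objects $t$ and $\triv_G\Phi^Gt$ become isomorphic under the finite localization $\Phi^G$. By \cite[Theorem~2.1]{Nee92}, they are joined by a roof in $\CC_G^c$ whose two cones lie in the thick tensor-ideal generated by finitely many $G/L_+$ with $L\ne G$. The subconjugates of such an $L$ form a closed subset of $\Sub(G)$ that does not contain $G$. For large $i$, the functor $\Phi^{K_i}$ therefore kills both cones, and $\Phi^{K_i}t\cong\Phi^{K_i}\triv_G\Phi^Gt\cong\Phi^Gt$.
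\end{proof}

\begin{Thm}\label{thm:points}
The map $(H,x)\mapsto\PP(H,x)$ is a homeomorphism
\[
\Sub(G)/G\times X_{\con}\xrightarrow{\ \sim\ }\Spc(\CC_G^c)_{\con},
\]
where the subscript denotes the constructible topology. If $\PP(H,x)\spz\PP(K,y)$, then $K\le_GH$ and $x\spz y$.
\end{Thm}

\begin{proof}
A jointly conservative family of geometric functors is jointly surjective on spectra \cite{BCHS24}, so the map is surjective by \ref{it:conservative}. The support of $G/L_+$ consists of the $\PP(H,x)$ with $H\le_GL$, and the support of $\triv_Gz$ consists of the $\PP(H,x)$ with $x\in\supp(z)$. This gives the last assertion, and injectivity follows from it. The constructible topology is generated by the sets $\supp(t)$ and their complements. The preimage of $\supp(t)$ is $\{(H,x)\mid x\in\supp(\Phi^Ht)\}$, which is clopen by Lemma~\ref{lem:locally-constant}. So we have a continuous bijection from a compact space to a Hausdorff space.
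\end{proof}

\begin{Rem}\label{rem:priestley}
A subset of a spectral space is closed if and only if it is constructibly closed and stable under specialization. It is Thomason if and only if it is constructibly open and stable under specialization. See \cite[Chapter~1]{DST19}. It thus remains to find the specializations. They will be described by the next two definitions.
\end{Rem}

\begin{Def}\label{def:step}
Let $K,H\le G$ and $x,y\in X$, with $y$ lying over $p$. We say that there is an \emph{abelian step} $(H,x)\to(K,y)$ if
\begin{enumerate}
\item $x\spz y$;
\item $K$ is a normal subgroup of $H$ and $H/K$ is abelian; and
\item $\pi_0(H/K)$ is a $p$-group of rank at most $\hgt(y)-\hgt(x)$.
\end{enumerate}
If $\hgt(y)=\infty$, we impose no bound on the rank. If $\hgt(y)=0$, the conditions say that $H/K$ is a torus, whichever prime is chosen.
\end{Def}

\begin{Def}\label{def:subcotoral}
A subgroup is \emph{cotoral} if it is normal and the quotient is a torus. Let $\Op(H)$ be the smallest open normal subgroup of $H$ of $p$-power index. A subgroup $K\le H$ is \emph{$p$-subcotoral} if $K\cap\Op(H)$ is cotoral in $\Op(H)$. For finite $H$ this says that $K\supseteq\Op(H)$, that is, that $K$ is $p$-subnormal.
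\end{Def}

\begin{Rem}\label{rem:cotoral}
A subgroup that contains a cotoral subgroup is cotoral. Being cotoral is also transitive. Indeed, let $N$ be cotoral in $O$ and let $O$ be cotoral in $O'$. The identity component of $O'$ acts trivially on the abelianization of $O$, whose automorphism group is discrete, so it normalizes $N$. Together with $O$ it generates $O'$. Hence $N$ is normal in $O'$, and $O'/N$ is compact, connected and solvable, so it is a torus.
\end{Rem}

\begin{Rem}\label{rem:reductions}
We will use two reductions repeatedly.
\begin{enumerate}
\item\label{it:local}
To decide whether $\PP(H,x)\spz\PP(K,y)$ for $x\spz y$, we may by \ref{it:loc} replace $\CC$ by its finite localization onto the generalizations of $y$. We then say that $\CC$ is \emph{local at $y$}. In that case a compact object vanishes as soon as $y$ is not in its support, $\CC$ is $p$-local if $y$ lies over $p$, and all points have height at most $\hgt(y)$.
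\item\label{it:subquotient}
If $K\trianglelefteq H\le G$, the continuous map induced by $\phigeom{K}\circ\res^G_H$ sends $\PP_{H/K}(L/K,x)$ to $\PP_G(L,x)$. So specializations for a subquotient of $G$ give specializations for $G$.
\end{enumerate}
Our first goal is to show that abelian steps are specializations.
\end{Rem}

\begin{Lem}\label{lem:test}
Let $t\in\CC_G^c$ satisfy $\res^G_1t=0$ and put $z:=\Phi^Gt$. Then we have $\tau_G(U(z^\vee\otimes z\otimes M))=0$ for every $M\in\CC$.
\end{Lem}

\begin{proof}
Since $z$ and $t$ are dualizable,
\begin{align*}
\Phi^G[EG_+,\triv_G(z^\vee\otimes z\otimes M)]
&\cong\Phi^G\bigl(t\otimes[EG_+,\triv_G(z^\vee\otimes M)]\bigr)\\
&\cong\Phi^G[t^\vee\otimes EG_+,\triv_G(z^\vee\otimes M)].
\end{align*}
This vanishes because $t^\vee\otimes EG_+=0$ by \ref{it:conservative}. Now apply $U$, and use \ref{it:adj} and \ref{it:phi}.
\end{proof}

\begin{Prop}\label{prop:circle}
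Let $y\in X$ lie over $p$ and have height $n$. Put $G=\bbT$ if $n<\infty$ and $G=C_p$ if $n=\infty$. Then $\PP_G(G,y)\spz\PP_G(1,y)$.
\end{Prop}

\begin{proof}
We may assume that $\CC$ is local at $y$. Let $t\in\CC_G^c$ satisfy $\res^G_1t=0$. We must show that $z:=\Phi^Gt$ vanishes. By Lemma~\ref{lem:test}, $\tau_G(K(n)\otimes\End(z))=0$. As $K(n)\otimes\End(z)$ is a sum of shifts of $K(n)$, property \ref{it:nonvanishing} forces $K(n)\otimes\End(z)=0$.

Suppose that $z\neq0$, so that $y\in\supp(z)$. If $n<\infty$, then $z\otimes F(n)\ne0$ and $z\otimes F(n+1)=0$. So $\End(z)\otimes\End(F(n))$ is a nonzero ring spectrum that is $K(i)$-acyclic for every $i\le\infty$. If $n=\infty$, the same is true of the colimit over $j$ of the nonzero ring spectra $\End(z\otimes F(1)\otimes\cdots\otimes F(j))$. Both conclusions contradict the nilpotence theorem.
\end{proof}

\begin{Prop}\label{prop:abelian}
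Let $x\spz y$ have heights $m\le n<\infty$, with $y$ lying over~$p$. If $A$ is a finite abelian $p$-group of rank at most $n-m$, then $\PP_A(A,x)\spz\PP_A(1,y)$.
\end{Prop}

\begin{proof}
We use induction on $n$. The claim is clear for $A=1$, so we may assume that $m<n$ and that $\CC$ is local at $y$. Put $Y:=\supp F(n)$ and $R:=[e_Y,E_n]$. By \ref{it:ivt}, $x$ specializes to a point $x'\in\Supp(R)$ of some height $m'<n$. Choose $A'\le A$ of rank $r\le n-m'$ such that $A/A'$ has rank at most $m'-m$. The inductive hypothesis and Remark~\ref{rem:reductions}\ref{it:subquotient} give $\PP_A(A,x)\spz\PP_A(A',x')$. It remains to show that $\PP_{A'}(A',x')\spz\PP_{A'}(1,y)$, and we may assume that $r\ge1$.

Let $t\in\CC_{A'}^c$ have trivial underlying object, and put $z:=\Phi^{A'}t$. We must show that $x'\notin\supp(z)$. The idempotent $e_Y$ is the image of the fibre $C$ of $\Sphere_{(p)}\to L_{n-1}^f\Sphere$. Hence
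\[
D:=U(z^\vee\otimes z\otimes R)\cong[C,E_n\otimes\End(z)]\cong L_{K(n)}(E_n\otimes\End(z))
\]
by \cite[Proposition~7.10]{HoSt99}. Lemma~\ref{lem:test} gives $\tau_{A'}(D)=0$, so $L^f_{n-r}D=0$ by~\ref{it:nonvanishing}. This means that the algebra $L^f_{n-r}\Sphere\otimes z^\vee\otimes z\otimes R$ vanishes. By \eqref{eq:supp}, all points of $\Supp(R)\cap\supp(z)$ have height greater than $n-r$. Since $m'\le n-r$, the point $x'$ is not one of them.
\end{proof}

\begin{Lem}\label{lem:open}
Let $\mathcal U\subseteq\Sub(G)$ be an open subset that is stable under passing to normal subgroups of index $p$. If $H\in\mathcal U$ and $K\le H$ is $p$-subcotoral, then $K\in\mathcal U$.
\end{Lem}

\begin{proof}
Put $O:=\Op(H)$ and $N:=K\cap O$. Every subgroup of a finite $p$-group is $p$-subnormal, so $KO\in\mathcal U$. The subgroup $N$ is normal in $KO$, and $KO/N$ is the semidirect product of the torus $T:=O/N$ and the finite $p$-group $K/N$. Let $L_j\le KO$ be the preimage of $T[p^j]\rtimes K/N$. The $L_j$ converge to $KO$, so some $L_j$ lies in $\mathcal U$. Since $L_j/N$ is a finite $p$-group containing $K/N$, it follows that $K\in\mathcal U$.
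\end{proof}

\begin{Cor}\label{cor:sufficient}
Let $x\spz y$, with $y$ lying over $p$. Then $\PP(H,x)\spz\PP(K,y)$ if there is an abelian step $(H,x)\to(K,y)$, or if $\hgt(y)=\infty$ and $K$ is a $p$-subcotoral subgroup of $H$.
\end{Cor}

\begin{proof}
First let $\hgt(y)<\infty$, and let $L/K$ be the identity component of $H/K$. By Remark~\ref{rem:reductions}\ref{it:subquotient}, Proposition~\ref{prop:abelian} gives $\PP(H,x)\spz\PP(L,y)$, and Proposition~\ref{prop:circle}, applied to one circle at a time, gives $\PP(L,y)\spz\PP(K,y)$.

Now let $\hgt(y)=\infty$. In an abelian step, the image of $\Op(H)$ in $H/K$ is the identity component, so $K$ is $p$-subcotoral in both cases. For $t\in\CC_G^c$, the set $\{L\mid y\in\supp(\Phi^Lt)\}$ satisfies the hypotheses of Lemma~\ref{lem:open}, by Lemma~\ref{lem:locally-constant} and Proposition~\ref{prop:circle}. Hence $\PP(H,x)\spz\PP(H,y)\spz\PP(K,y)$.
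\end{proof}

\begin{Rem}
We turn to the converse, beginning with finite heights. The idea is to complete at the target of a specialization and use \ref{it:ivt} to find its last step.
\end{Rem}

\begin{Prop}\label{prop:necessary-finite}
If $\PP(H,x)\spz\PP(K,y)$ and $\hgt(y)<\infty$, then there is a finite chain of abelian steps from $(H,x)$ to $(K',y)$ for some conjugate $K'$ of $K$.
\end{Prop}

\begin{proof}
Put $n:=\hgt(y)$. We use induction on the pair $(n,\dim G-\dim K)$, ordered lexicographically. We may assume that $\CC$ is local at $y$, and we fix a prime $p$ over which $y$ lies. Consider the finite localization $\TT:=f_K\otimes\CC_G$. Its spectrum consists of the points $\PP(L,w)$ with $K\le_GL$, so it contains both given points. In $\Spc(\TT^c)$, let
\[
Y:=\supp(G/K_+\otimes F(n))=\{\PP(K,w)\mid\hgt(w)=n\}.
\]
If $\PP(H,x)\in Y$, then $H$ is conjugate to $K$ and $(H,x)\to(H,y)$ is an abelian step. Otherwise \ref{it:ivt} provides a specialization
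\[
\PP(H,x)\spz\PP(H',x')\in\Supp(R)\smallsetminus Y,\qquad\text{where } R:=[e_Y,E_n]\in\TT.
\]
Put $m:=\hgt(x')$. We regard $R$ as a commutative algebra in $\CC_G$ and check that \ref{it:vanishing} applies to the commutative $\triv_G(E_n)$-algebra $UR$.

If $Z\in\Sp^G$ satisfies $\Phi^KZ=0$, then $Z\otimes f_K\otimes G/K_+=0$ by \eqref{eq:isolate}. Hence $Z\otimes e_Y=0$, and so $[Z,UR]\cong U[Z,R]=0$. Next, \eqref{eq:supp} shows that
\[
R\otimes f_{H'}\otimes G/H'_+\otimes F(m)\neq0.
\]
By \eqref{eq:isolate}, the algebra $\End(F(m))\otimes\Phi^{H'}R$ is nonzero. Applying $U$ gives $F(m)\otimes\Phi^{H'}UR\ne0$. We have $x'\spz y$ because $\CC$ is local at $y$. So \ref{it:vanishing} says that there is an abelian step $(H',x')\to(K',y)$ for some conjugate $K'$ of $K$.

If $m=n$, then $H'/K'$ is a torus, and it is nontrivial because $\PP(H',x')\notin Y$. Thus either $m<n$, or $m=n$ and $\dim H'>\dim K$. By induction there is a chain of abelian steps from $(H,x)$ to a conjugate of $(H',x')$. We append the corresponding conjugate of the step just found.
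\end{proof}

\begin{Rem}
At infinite height the obstruction comes from the Burnside ring, as it does for spectra; compare \cite{BS17,BGH20}.
\end{Rem}

\begin{Lem}\label{lem:burnside}
If $K\le H$ is not $p$-subcotoral, there is a finite $p$-local $H$-spectrum $t$ such that $\Phi^Kt=0$ and $\Phi^Ht$ has type $0$.
\end{Lem}

\begin{proof}
Among the subgroups $L$ of $H$ that contain $K$ as a $p$-subcotoral subgroup, choose one of maximal dimension. Put $O:=\Op(L)$ and $W:=N_H(O)/O$. Let $T$ be a maximal torus of $W$, and let $S\le N_W(T)$ be the preimage of a Sylow $p$-subgroup of $N_W(T)/T$. The Euler characteristic of $W/S$ is prime to $p$, so the finite $p$-group $L/O$ has a fixed point on $W/S$. After conjugating $S$ and $T$, we may assume that $L/O\le S$.

Let $L'\le N_H(O)$ be the preimage of $S$. Then $\Op(L')$ is the preimage of $T$, so $O$ is cotoral in $\Op(L')$. By Remark~\ref{rem:cotoral}, $K$ is $p$-subcotoral in $L'$. In particular $L'\neq H$, and the maximality of $\dim L$ forces $T=1$. Hence $W$ is finite, $S$ is a Sylow $p$-subgroup of $W$, and $\Op(L')=O$. It follows that $N_H(L')\le N_H(O)$, so $k:=|N_H(L')/L'|$ is finite and prime to $p$.

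Let $u\colon\Sphere\to\Sphere$ be the equivariant Euler characteristic of $H/L'$. The degree of $\Phi^Mu$ is $\chi((H/L')^M)$ \cite[Section~V.1]{LMS86}. This is $0$ for $M=H$ and $k$ for $M=L'$. The spectrum $\Phi^{L'}\cone(u-k)$ has nonzero mod $p$ homology. By Corollary~\ref{cor:sufficient} for $\CC=\Sp$, so does $\Phi^K\cone(u-k)$. Thus the degree of $\Phi^Ku$ is congruent to $k$ modulo~$p$, and we can take $t:=\cone(u)_{(p)}$.
\end{proof}

\begin{Prop}\label{prop:necessary-infinite}
If $\PP(H,x)\spz\PP(K,y)$ and $y$ lies over $p$, then $K$ is conjugate to a $p$-subcotoral subgroup of $H$.
\end{Prop}

\begin{proof}
Suppose not. The $G$-conjugates of $K$ contained in $H$ form a compact subset of $\Sub(H)$. Lemma~\ref{lem:burnside} provides an $H$-spectrum for each of them, and by Lemma~\ref{lem:locally-constant} finitely many of these suffice. Their tensor product $t$ has $\Phi^Ht$ of type~$0$ and $\Phi^{K'}t=0$ for every such conjugate $K'$. Put $s:=\coind_H^G(t^\vee\otimes t)$. This is a finite $p$-local $G$-spectrum by the Wirthm\"uller isomorphism \cite[Section~II.6]{LMS86}, and $\Phi^Ks=0$ by \ref{it:coind}. The counit gives a ring map $\Phi^Hs\to\Phi^H(t^\vee\otimes t)$, so $\Phi^Hs$ has type~$0$. After localizing $\CC$ at $y$, the support of $s$ therefore contains $\PP(H,x)$ but not $\PP(K,y)$. This is a contradiction.
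\end{proof}

\begin{Thm}\label{thm:topology}
Let $G$ be a compact Lie group and let $\CC$ be a coefficient category. Let $H,K\le G$ and $x,y\in X=\Spc(\CC^c)$, with $y$ lying over $p$.
\begin{enumerate}
\item If $\hgt(y)<\infty$, then $\PP(H,x)\spz\PP(K,y)$ if and only if there is a finite chain of abelian steps
\[
(H,x)=(H_0,x_0)\to(H_1,x_1)\to\cdots\to(H_s,x_s)=(K',y)
\]
with $K'$ conjugate to $K$.
\item If $\hgt(y)=\infty$, then $\PP(H,x)\spz\PP(K,y)$ if and only if $x\spz y$ and $K$ is conjugate to a $p$-subcotoral subgroup of $H$.
\end{enumerate}
The closed subsets of $\Spc(\CC_G^c)$ are the closed subsets of $\Sub(G)/G\times X_{\con}$ that are stable under these specializations.
\end{Thm}

\begin{proof}
The conditions are sufficient by Corollary~\ref{cor:sufficient}. They are necessary by Propositions~\ref{prop:necessary-finite} and~\ref{prop:necessary-infinite} together with Theorem~\ref{thm:points}. The last assertion follows from Theorem~\ref{thm:points} and Remark~\ref{rem:priestley}.
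\end{proof}

\begin{Exa}
Let $\CC$ be the derived category of a commutative ring $R$, so that $X=\Spec(R)$. A prime has height $0$ or $\infty$ according as its residue characteristic is zero or positive. By Theorem~\ref{thm:topology} and Remark~\ref{rem:cotoral}, $\PP(H,\mathfrak p)\spz\PP(K,\mathfrak q)$ if and only if $\mathfrak p\subseteq\mathfrak q$ and $K$ is conjugate to a subgroup of $H$ that is cotoral (if $\mathfrak q$ has residue characteristic $0$) or $p$-subcotoral (if it has residue characteristic $p$). For $R=\bbZ$ and finite $G$, this is \cite[Theorem~2.36]{PSW22}.
\end{Exa}

\begin{Def}
For $K\le H$, consider the finite subnormal chains from $K$ to $H$ in which every factor is a torus or a finite cyclic $p$-group. Let $\ell_p(H,K)$ be the least number of finite factors in such a chain, or $\infty$ if there is none.
\end{Def}

\begin{Cor}\label{cor:spectra}
Let $G$ be a compact Lie group, let $H,K\le G$, and let $0\le m\le n<\infty$. The following are equivalent:
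\begin{enumerate}
\item For every finite $p$-local $G$-spectrum $t$, if $K(n)_*\Phi^Kt=0$ then $K(m)_*\Phi^Ht=0$.
\item Some conjugate $K'\le H$ of $K$ satisfies $\ell_p(H,K')\le n-m$.
\end{enumerate}
\end{Cor}

\begin{proof}
Take $\CC=\Sp_{(p)}$, so that $X$ is the chain $0\spz1\spz\cdots\spz\infty$. Then (a) says that $\PP(H,m)\spz\PP(K,n)$. An abelian step whose group of components has rank $r$ can be refined into $r$ cyclic factors and a torus. Conversely, a chain as in (b) becomes a chain of abelian steps if we raise the height by one at each finite factor and then raise it to $n$.
\end{proof}

\begin{Exa}
Let $G=O(2)$ and $p=2$, and let $K$ be generated by a reflection. Then $K$ is $2$-subcotoral in $G$. However, the only proper normal subgroup of $G$ with abelian quotient is $SO(2)$, so $\ell_2(G,K)=\infty$. For $\CC=\Sp_{(2)}$, the point $\PP(G,0)$ thus specializes to $\PP(K,\infty)$, but not to $\PP(K,n)$ for any finite $n$.
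\end{Exa}

\begin{Cor}\label{cor:pullback}
The canonical map
\[
\Spc(\CC_G^c)\longrightarrow X\times_{\Spc(\Sp^c)}\Spc((\Sp^G)^c)
\]
is a continuous bijection. It is a homeomorphism in each of the following cases:
\begin{enumerate}
\item $G$ is abelian, or is finite with abelian Sylow subgroups.
\item Every specialization $x\spz y$ in $X$ with $\hgt(x)<\hgt(y)<\infty$ passes through a point of height $\hgt(x)+1$.
\end{enumerate}
If $G$ is finite and has a nonabelian Sylow $p$-subgroup $P$, then it is not a homeomorphism for $\CC=\Mod(E_n)$ with $n\ge\ell_p(P,1)$.
\end{Cor}

\begin{proof}
By Theorem~\ref{thm:points} the map is a spectral bijection. By Remark~\ref{rem:priestley} it is a homeomorphism if and only if it reflects specializations. At infinite height it always does so. Let $x\spz y$ have finite heights $m\le n$ and suppose that $\ell_p(H,K)\le n-m$. In case (a), $K$ is normal in $H$ with abelian quotient; for finite $G$ this holds because $K\supseteq\Op(H)$. Then $\pi_0(H/K)$ is a $p$-group of rank at most $\ell_p(H,K)$, so $(H,x)\to(K,y)$ is an abelian step. In case (b), we can refine $x\spz y$ to a chain that meets every intermediate height, and argue as in Corollary~\ref{cor:spectra}.

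For $\CC=\Mod(E_n)$ we have $X=\Spec(\pi_0E_n)$ by \cite{DS16}. Let $x=(u_1,\dots,u_{n-1})$, which has height $0$, and let $y$ be the maximal ideal, which has height $n$. The closure of $x$ is $\{x,y\}$. A chain of abelian steps from $(P,x)$ to $(1,y)$ could therefore change the subgroup only once, which is impossible for nonabelian $P$. On the other hand, the images of these points in the fibre product are related by Corollary~\ref{cor:spectra}.
\end{proof}

\begin{Exa}
The spectrum of the $E(n)$-local category is the chain $0\spz\cdots\spz n$ \cite[Theorem~6.9]{HoSt99}, so case (b) applies. The spectrum of $E(n)$-local $G$-spectra is therefore the subspace of $\Spc((\Sp^G_{(p)})^c)$ of points of height at most $n$, for every compact Lie group $G$. For finite groups this was conjectured in \cite{BHS23}.
\end{Exa}

\begin{Rem}
In the classification of thick tensor-ideals, the distinction between finite and infinite height disappears.
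\end{Rem}

\begin{Thm}\label{thm:classification}
Call a subset $Y\subseteq\Sub(G)/G\times X_{\con}$ \emph{admissible} if it is open and if, for every abelian step $(H,x)\to(K,y)$ with $(H,x)\in Y$, we have $(K,y)\in Y$. Then
\[
Y\longmapsto\{t\in\CC_G^c\mid\{H\}\times\supp(\Phi^Ht)\subseteq Y\text{ for all }H\le G\}
\]
is an inclusion-preserving bijection from the admissible subsets to the thick tensor-ideals of $\CC_G^c$. The supports of compact objects are the clopen admissible subsets.
\end{Thm}

\begin{proof}
By Theorem~\ref{thm:points}, Remark~\ref{rem:priestley} and Corollary~\ref{cor:sufficient}, Thomason subsets are admissible. Conversely, let $Y$ be admissible. It is stable under specializations to points of finite height by Theorem~\ref{thm:topology}(a). If $\hgt(y)=\infty$, we apply Lemma~\ref{lem:open} to $\{L\mid(L,y)\in Y\}$ and use Theorem~\ref{thm:topology}(b). So $Y$ is Thomason. Since $\CC_G^c$ is rigid, its thick tensor-ideals correspond to the Thomason subsets \cite[Theorem~4.10]{Bal05}. The supports of objects are the closed subsets with quasi-compact complement \cite[Proposition~2.14]{Bal05}, that is, the constructible Thomason subsets.
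\end{proof}

\begin{Cor}\label{cor:types}
Let $G$ be a compact Lie group and let $f\colon\Sub(G)/G\to\bbN\cup\{\infty\}$ be a function. There is a finite $p$-local $G$-spectrum $t$ such that $\Phi^Ht$ has type $f(H)$ for all $H$ if and only if $f$ is locally constant and, for all $K\trianglelefteq H\le G$,
\[
f(K)\le\begin{cases}f(H)&\text{if $H/K$ is a torus,}\\ f(H)+1&\text{if $H/K$ is a finite cyclic $p$-group.}\end{cases}
\]
Here the zero spectrum has type $\infty$.
\end{Cor}

\begin{proof}
Local constancy is necessary by Lemma~\ref{lem:locally-constant}. If it holds, then the set of pairs $(H,m)$ with $f(H)<\infty$ and $f(H)\le m\le\infty$ is clopen. This set is admissible exactly when the displayed inequalities hold.
\end{proof}

\section{Construction of \texorpdfstring{$\CC_G$}{CG} and equivariant spectra}\label{sec:construction}

We now construct $\CC_G$ and verify \ref{it:adj}--\ref{it:coind}. Everything is obtained by base change from the coefficient category $\Sp^G$ of genuine $G$-spectra, for which we refer to \cite{LMS86} and \cite[Section~2]{BGH20}.

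\begin{Def}
Let $\CC_G:=\CC\otimes\Sp^G$ be the tensor product of presentable stable $\infty$-categories \cite[Section~4.8]{Lur17}. For each colimit-preserving functor $\theta\colon\Sp^G\to\Sp^{G'}$, we also write $\theta$ for $\id_{\CC}\otimes\,\theta$.
\end{Def}

\begin{Rem}\label{rem:generators}
The category $\CC_G$ is compactly generated by the objects $\triv_G(z)\otimes G/H_+$ with $z\in\CC^c$ and $H\le G$. These are dualizable and include the unit, so $\CC_G$ is a coefficient category. Tensor products of categories commute with the formation of module categories \cite[Theorem~4.8.4.6]{Lur17}. In particular $\Mod(\bbE)_G\simeq\Mod_{\triv_G\bbE}(\Sp^G)$, which is the category studied in \cite{PSW22,BHS23}. Applied to the idempotent algebra of a finite localization of $\CC$, the same fact gives \ref{it:loc}.
\end{Rem}

\begin{Rem}
Since $\unit\in\CC$ is compact, the right adjoint $U$ of $\Sp\to\CC$ preserves colimits. We can therefore tensor this adjunction with $\Sp^G$, so the right adjoint of $\Sp^G\to\CC_G$ is $U\otimes\id$. Both adjoints commute with every functor $\id_{\CC}\otimes\,\theta$. Taking $\theta=Z\otimes-$ gives the projection formula in \ref{it:adj}, and the formula for internal homs follows by adjunction. The functors and relations in \ref{it:phi} are base changed from $G$-spectra. For its last assertion, recall that $\phigeom{N}$ identifies $\Sp^{G/N}$ with the modules over the idempotent algebra $f_N$ in $\Sp^G$ \cite[Section~II.9]{LMS86}, and apply Remark~\ref{rem:generators}.
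\end{Rem}

\begin{Lem}
Properties \ref{it:conservative} and \ref{it:coind} hold.
\end{Lem}

\begin{proof}
Property \ref{it:conservative} holds for $\CC=\Sp$ by \cite[Proposition~3.3.10]{Sch18}. In general, suppose that $\Phi^Ht=0$ for all $H$. For $z\in\CC^c$, the $G$-spectrum $U(\triv_G(z^\vee)\otimes t)$ has geometric fixed points $U(z^\vee\otimes\Phi^Ht)=0$, so it vanishes. Thus there are no nonzero maps from shifts of the generators to $t$, and $t=0$.

For \ref{it:coind}, put $\Gamma:=f_K\otimes G/K_+$. The hypothesis implies that all geometric fixed points of $\res^G_H\Gamma\otimes t$ vanish. By the projection formula \cite[Proposition~2.15]{BDS16},
\[
\Gamma\otimes\coind_H^Gt\cong\coind_H^G(\res^G_H\Gamma\otimes t)=0.
\]
Now apply \eqref{eq:isolate}, which depends only on \ref{it:phi} and \ref{it:conservative}.
\end{proof}

\section{Complex bordism and the Tate construction}\label{sec:descent}

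This section proves \ref{it:ivt}. No group is involved. We fix a $p$-local coefficient category $\TT$ and an object $c\in\TT^c$, and we put $Y:=\supp(c)$. All spectra, including $\MU$, are localized at $p$.

\begin{Rem}
The Tate construction along $Y$ is the exact functor
\[
t_Y(M):=f_Y\otimes[e_Y,M]\cong[f_Y,\Sigma e_Y\otimes M];
\]
see \cite{Gre01}. The first formula shows that it is lax symmetric monoidal. It commutes with tensoring by compact objects.
\end{Rem}

\begin{Thm}\label{thm:descent}
Let $z\in\TT^c$. If $t_Y(\MU)\otimes z=0$, then $\supp(z)\smallsetminus Y$ is the support of a compact object.
\end{Thm}

\begin{Rem}
By \cite[Proposition~2.29]{PSW22}, the conclusion is equivalent to $t_Y(z)=0$. We will push the splitting of $\MU\otimes z$ into a skeleton of $\MU$, and use it to build an object that is small on $Y$ and large away from $Y$. An idempotent then turns this difference in size into a difference in support. The idempotent comes from the staircase partitions used by Jeff Smith.
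\end{Rem}

\begin{Lem}\label{lem:idempotent}
Let $a$ and $b$ be positive integers with $11b\le a$. There are $N\geq1$ and an idempotent $\varepsilon\in\bbZ_{(p)}[\Sigma_N]$ such that
\[
\varepsilon\cdot(\bbQ^a)^{\otimes N}\neq0\qquad\text{and}\qquad\varepsilon\cdot(\bbQ^b)^{\otimes N}=0.
\]
\end{Lem}

\begin{proof}
Let $\lambda$ be the partition with parts $\lambda_i=(p-1)(a-i)$ for $1\le i<a$. Its size is $N=(p-1)a(a-1)/2$. Consider the box in row $i$ and column $j$, where $(p-1)(k-1)<j\le(p-1)k$. That column has length $a-k$, so the hook length of the box is
\[
p(a-i)-(j+k-1),\qquad\text{with}\quad p(k-1)<j+k-1<pk.
\]
All hook lengths are thus prime to $p$ and less than $p(a-1)$. Let $S^\lambda$ be the corresponding irreducible rational representation of $\Sigma_N$, with character $\chi_\lambda$. By the hook length formula, $N!/\dim S^\lambda$ is prime to $p$. Hence the projector
\[
\varepsilon:=\frac{\dim S^\lambda}{N!}\sum_{\sigma\in\Sigma_N}\chi_\lambda(\sigma)\,\sigma
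\]
onto the $S^\lambda$-isotypic component has coefficients in $\bbZ_{(p)}$. Since $\lambda$ has at most $a$ rows, $S^\lambda$ occurs in $(\bbQ^a)^{\otimes N}$ by Schur--Weyl duality. On the other hand, $N!\ge(N/\mathrm e)^N$ gives
\[
\dim S^\lambda\ge\Bigl(\frac{N}{\mathrm e\,p(a-1)}\Bigr)^N=\Bigl(\frac{(p-1)a}{2\mathrm ep}\Bigr)^N\ge\Bigl(\frac a{4\mathrm e}\Bigr)^N>b^N,
\]
so $S^\lambda$ does not occur in $(\bbQ^b)^{\otimes N}$.
\end{proof}

\begin{Not}
Give $\MU$ its cell structure with one cell of dimension $2j$ for each partition of $j$. Let $A_d$ be the $2d$-skeleton, and let $\eta_d\colon\Sphere=A_0\to A_d$ be the inclusion.
\end{Not}

\begin{Lem}\label{lem:skeleta}
For every $d\ge1$ there are integers $k\geq0$ and $N\geq1$ and an idempotent $\varepsilon\in\bbZ_{(p)}[\Sigma_N]$ with the following properties, where
\[
A\xrightarrow{\ \iota\ }A'\xrightarrow{\ \pi\ }B\qquad\text{denotes}\qquad A_k\to A_{k+d}\to A_{k+d}/A_k.
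\]
\begin{enumerate}
\item There is a map $\mu\colon A\otimes A_d\to A'$ with $\mu\circ(A\otimes\eta_d)=\iota$.
\item The summand $\varepsilon A'^{\otimes N}$ of $A'^{\otimes N}$ has type $0$.
\item We have $\pi^{\otimes N}\circ\varepsilon=0$.
\item The map $\MU\otimes\pi^{\otimes N}$ is a split epimorphism.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\rho(k)$ be the number of cells of $A_k$. The series
\[
\sum_k\rho(k)x^k=(1-x)^{-1}\prod_{j\ge1}(1-x^j)^{-1}
\]
converges for $|x|<1$, so $\rho$ grows subexponentially. There is therefore a $k$ with $\rho(k+d)\le\frac{11}{10}\rho(k)$. Then $a:=\rho(k+d)$ and $b:=a-\rho(k)$ satisfy $11b\le a$. Take $N$ and $\varepsilon$ from Lemma~\ref{lem:idempotent}.

The homology groups of $A'$ and $B$ are free of total ranks $a$ and $b$, and lie in even degrees. So $\varepsilon A'^{\otimes N}$ has nonzero rational homology, which is (b). The homology of $\varepsilon B^{\otimes N}$ is torsion-free and rationally trivial, so this finite spectrum vanishes. As $\pi^{\otimes N}$ is equivariant, (c) follows. For (d), the map $\MU\otimes\pi^{\otimes N}$ is a map of free $\MU$-modules that is surjective on homotopy groups. Finally, the cells of $\MU/A'$ have dimension at least $2(k+d)+2$. Hence $A'\to\MU$ induces a bijection on homotopy classes of maps out of $A\otimes A_d$ and out of $A$. The multiplication of $\MU$ thus lifts to a map $\mu$ as in (a).
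\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
We work in the homotopy category. Let $\tau$ be the symmetry of $z\otimes z$.

\emph{Step 1: the splitting.} For $w=z$ and for $w=z\otimes z$, the hypothesis gives
\[
[f_Y\otimes w,\Sigma e_Y\otimes\MU\otimes w]\cong t_Y(\MU)\otimes w\otimes w^\vee=0.
\]
So restriction along $e_Y\otimes w\to w$ identifies the graded maps $w\to e_Y\otimes\MU\otimes w$ with the graded maps $e_Y\otimes w\to e_Y\otimes\MU\otimes w$. The long exact sequence obtained by mapping $w$ into the idempotent triangle of $\MU\otimes w$ therefore splits. In other words, $u\mapsto(e_Y\otimes u,f_Y\otimes u)$ is a bijection from $\Hom(w,\MU\otimes w)$ to
\[
\Hom(e_Y\otimes w,e_Y\otimes\MU\otimes w)\times\Hom(f_Y\otimes w,f_Y\otimes\MU\otimes w).
\]
Let $\alpha\colon z\to\MU\otimes z$ be the map that agrees with the unit map after tensoring with $e_Y$ and vanishes after tensoring with $f_Y$. Injectivity for $w=z\otimes z$ shows that $(\alpha\otimes z)\circ\tau=(\MU\otimes\tau)\circ(\alpha\otimes z)$. Note also that $c\otimes e_Y\cong c$.

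The objects $z$, $c\otimes z$ and $z\otimes z$ are compact. For some $d\geq1$, we can therefore lift $\alpha$ to a map $\alpha_d\colon z\to A_d\otimes z$ such that
\[
f_Y\otimes\alpha_d=0,\qquad c\otimes\alpha_d=c\otimes\eta_d\otimes z,\qquad(\alpha_d\otimes z)\circ\tau=(A_d\otimes\tau)\circ(\alpha_d\otimes z).
\]
Here the first equation is equivalent to the vanishing of the composite $z\to A_d\otimes z\to f_Y\otimes A_d\otimes z$, whose source is compact.

\emph{Step 2: a cone.} Apply Lemma~\ref{lem:skeleta} to this $d$. Put $\varphi:=(\mu\otimes z)\circ(A\otimes\alpha_d)$ and complete it to an exact triangle
\[
A\otimes z\xrightarrow{\ \varphi\ }A'\otimes z\xrightarrow{\ q\ }w\longrightarrow\Sigma A\otimes z.
\]
The three equations of Step 1 have the following consequences.
\begin{enumerate}[label=(\roman*)]
\item We have $f_Y\otimes\varphi=0$, so $f_Y\otimes q$ is a split monomorphism.
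\item We have $c\otimes\varphi=c\otimes\iota\otimes z$, so $c\otimes q$ is the composite of $c\otimes\pi\otimes z$ with an isomorphism $c\otimes B\otimes z\cong c\otimes w$.
\item We have $(\varphi\otimes z)\circ(A\otimes\tau)=(A'\otimes\tau)\circ(\varphi\otimes z)$, so there is an endomorphism $s$ of $w\otimes z$ with $s\circ(q\otimes z)=(q\otimes z)\circ(A'\otimes\tau)$.
\end{enumerate}

\emph{Step 3: extending the idempotent.} Consider the map
\[
Q:=q^{\otimes N}\otimes z\colon\quad V:=(A'\otimes z)^{\otimes N}\otimes z\longrightarrow W:=w^{\otimes N}\otimes z.
\]
The group $\Sigma_N\times\Sigma_{N+1}$ acts on $V\cong A'^{\otimes N}\otimes z^{\otimes(N+1)}$ by permuting the copies of $A'$ and the copies of $z$ separately. Say that an endomorphism $u$ of $V$ \emph{extends} if $Qu=u'Q$ for some endomorphism $u'$ of $W$. The endomorphisms that extend form a $\bbZ_{(p)}$-algebra. For $\sigma\in\Sigma_N$, the element $(\sigma,\sigma)$ extends, by permuting the copies of $w$. The transposition of the $i$th and the last copy of $z$ also extends, by applying the map $s$ of (iii) to the $i$th copy of $w$ and the last factor of $W$. These elements generate $\Sigma_N\times\Sigma_{N+1}$. In particular, the idempotent $\bar\varepsilon:=\varepsilon\otimes z^{\otimes(N+1)}$, which acts only on the copies of $A'$, extends. Choose $\theta\colon W\to W$ with $\theta Q=Q\bar\varepsilon$, and put
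\[
v:=\cone(\id_W-\theta).
\]
This is a compact object with $\supp(v)\subseteq\supp(z)$. We will show that $\supp(v)=\supp(z)\smallsetminus Y$.

\emph{Step 4: away from $Y$.} Let $\PP\in\supp(z)\smallsetminus Y$ and pass to the localization of $\TT$ at~$\PP$. There $Q$ is a split monomorphism by (i), and
\[
(\id_W-\theta)Q\bar\varepsilon=Q(\bar\varepsilon-\bar\varepsilon^2)=0.
\]
If $v$ vanished at $\PP$, then $\id_W-\theta$ would be invertible, so $\bar\varepsilon$ would be zero. Its image $\varepsilon A'^{\otimes N}\otimes z^{\otimes(N+1)}$ would then lie in $\PP$. This is impossible, because $\PP\in\supp(z)$ and the type $0$ spectrum of Lemma~\ref{lem:skeleta}(b) has full support. So $\PP\in\supp(v)$.

\emph{Step 5: on $Y$.} By (ii), the map $c^{\otimes N}\otimes Q$ is the composite of $c^{\otimes N}\otimes\pi^{\otimes N}\otimes z^{\otimes(N+1)}$ with an isomorphism. Lemma~\ref{lem:skeleta}(c) gives
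\[
c^{\otimes N}\otimes\theta Q=c^{\otimes N}\otimes Q\bar\varepsilon=0,
\]
and Lemma~\ref{lem:skeleta}(d) shows that $\MU\otimes c^{\otimes N}\otimes Q$ is a split epimorphism. Hence $\MU\otimes c^{\otimes N}\otimes\theta=0$, and so $\MU\otimes c^{\otimes N}\otimes v=0$. The endomorphism ring spectrum of the compact object $c^{\otimes N}\otimes v$ is then $\MU$-acyclic, so it vanishes by the nilpotence theorem. Thus $\supp(v)\cap Y=\varnothing$.
\end{proof}

\begin{Rem}
Theorem~\ref{thm:descent} allows us to replace the Tate ring $t_Y(\unit)$ in the intermediate value theorem of \cite{BS25} by a complex oriented one.
\end{Rem}

\begin{Cor}\label{cor:ivt}
Suppose that $\PP\notin Y$ specializes to a point of $Y$. Then $\PP$ specializes to a point of $\Supp(t_Y(\MU))$. If all points of $\Spc(\TT^c)$ have height at most $n<\infty$, then $\PP$ specializes to a point of $\Supp(t_Y(E_n))$.
\end{Cor}

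\begin{proof}
Let $z$ be a compact object with $\PP\in\supp(z)$. The set $\supp(z)\smallsetminus Y$ contains $\PP$ but not all of its specializations, so it is not closed. By Theorem~\ref{thm:descent}, $t_Y(\MU)\otimes z\neq0$.

Under the hypothesis on heights, we also have $t_Y(E_n)\otimes z\ne0$. Suppose otherwise. The spectra $M$ with $t_Y(M)\otimes z=0$ form a thick subcategory, which then contains all $E_n$-modules because $t_Y$ is lax monoidal. By the Hopkins--Ravenel theorem \cite[Chapter~8]{Rav92}, the thick subcategory generated by the $E_n$-modules contains $L_n\MU$. We have $L_n\MU\simeq L_n^f\MU$ \cite[Corollary~1.10]{Hov95}, and $\MU\to L_n^f\MU$ becomes an isomorphism in $\TT$. So $t_Y(\MU)\otimes z=0$, a contradiction.

Let $R$ be $t_Y(\MU)$ or $t_Y(E_n)$, as the case may be. By \eqref{eq:supp}, $\Supp(R)$ meets every set $\supp(z)$ that contains $\PP$. These sets are constructibly closed, they are stable under finite intersections, and their intersection is the closure of $\PP$. As $\Supp(R)$ is compact in the constructible topology, it meets that closure.
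\end{proof}

\begin{Rem}
The ring $t_Y(E_n)$ is an algebra over both $f_Y$ and $[e_Y,E_n]$, so its support lies in $\Supp([e_Y,E_n])\smallsetminus Y$. This establishes \ref{it:ivt}.
\end{Rem}

\section{Geometric fixed points of Borel spectra}\label{sec:borel}

It remains to prove \ref{it:vanishing} and \ref{it:nonvanishing}. The calculations are of a familiar kind (see \cite{HKR00,MNN19,BHN19}), but we need them for compact Lie groups and for noncommutative algebras. We write $b_G(M):=[EG_+,\triv_GM]$, so that $\tau_G=\Phi^G\circ b_G$. Both functors are lax symmetric monoidal.

\begin{Rem}\label{rem:euler}
Let $A$ be an abelian compact Lie group and let $M$ be a module over a complex oriented ring spectrum. The idempotent $f_A$ is the colimit of the spheres $S^V$, where $V$ runs over the complex representations with $V^A=0$. The Thom isomorphism therefore gives
\[
\pi_*\tau_A(M)\cong M^{-*}(BA)[e_\chi^{-1}\mid\chi\ne1],
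\]
where $e_\chi$ is the Euler class of the character $\chi$. For $A=\bbT$ and $M=K(n)$ with $n<\infty$, we are inverting the nonzero series $[k](x)$, for $k\neq0$, in the domain $K(n)^*[[x]]$. So $\tau_{\bbT}(K(n))\ne0$. The spectrum $\tau_{C_p}(\HFp)$ is also nonzero, as its homotopy is the Tate cohomology of $C_p$.
\end{Rem}

\begin{Not}
For $n\ge1$, write $E:=E_n$ and $E^0=W(\mathbb F_{p^n})[[u_1,\dots,u_{n-1}]]$, and put $u_0:=p$ and $u_n:=1$. The \emph{chromatic height} of a prime of $E^0$ is the least $m$ such that $u_m$ does not belong to it. For a finite abelian $p$-group $A$, put $S_A:=\pi_0\tau_A(E)$.
\end{Not}

\begin{Lem}\label{lem:image}
Let $A$ be a finite abelian $p$-group of rank $r$. Then $S_A$ is flat over $E^0$, and the image of $\Spec(S_A)\to\Spec(E^0)$ consists of the primes of chromatic height at most $n-r$.
\end{Lem}

\begin{proof}
The ring $E^0(BA)$ is finite free over $E^0$, and it represents the homomorphisms from the character group $A^\vee$ to the $p$-divisible group $\mathbb G$ of $E$ \cite[Section~5]{HKR00}. Its localization $S_A$ is therefore flat. Let $E^0\to\kappa$ be a map to an algebraically closed field whose kernel has chromatic height $m$. Over $\kappa$ the connected part of $\mathbb G$ has height $m$, so $\mathbb G(\kappa)\cong(\bbQ_p/\bbZ_p)^{n-m}$. The value of $e_\chi$ at a homomorphism $A^\vee\to\mathbb G(\kappa)$ is the coordinate of the image of $\chi$, which vanishes only at the identity. So the $\kappa$-points of $S_A$ are the injective homomorphisms $A^\vee\to(\bbQ_p/\bbZ_p)^{n-m}$. These exist if and only if $r\le n-m$.
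\end{proof}

\begin{Prop}
Property \ref{it:nonvanishing} holds.
\end{Prop}

\begin{proof}
The first two assertions are in Remark~\ref{rem:euler}. For the third, $L_{K(n)}(E\otimes BA_+)$ is a finite free $E$-module and $D$ is $K(n)$-local. Hence $D^*(BA)\cong D^*\otimes_{E^0}E^0(BA)$, and so
\[
0=\pi_0\tau_A(D)\cong\pi_0D\otimes_{E^0}S_A.
\]
Let $J$ be the kernel of $E^0\to\pi_0D$. By flatness, $E^0/J\otimes_{E^0}S_A=0$. By Lemma~\ref{lem:image}, every prime containing $J$ contains $u_0,\dots,u_{n-r}$, so these elements are nilpotent in $\pi_0D$. Since $u_i$ is invertible in $K(i)_*E$, it follows that $D$ is $K(i)$-acyclic for $i\le n-r$. The ring spectrum $L^f_{n-r}D$ is then $K(i)$-acyclic for all $i\le\infty$, so it vanishes.
\end{proof}

\begin{Prop}\label{prop:borel-vanishing}
Let $\Gamma$ be a compact Lie group and let $0\le m\le n<\infty$. If $F(m)\otimes\tau_\Gamma(E_n)\ne0$, then $\Gamma$ is abelian and $\pi_0\Gamma$ is a $p$-group of rank at most $n-m$.
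\end{Prop}

\begin{proof}
If $\Gamma$ is not abelian, it has an irreducible complex representation $V$ of dimension $d\ge2$, and the projective space $\mathbb P(V)$ has no fixed points. The powers of the Euler class of the tautological line bundle define a map
\[
\bigoplus_{i=0}^{d-1}\Sigma^{-2i}b_\Gamma(E_n)\longrightarrow[\mathbb P(V)_+,b_\Gamma(E_n)]\cong(\mathbb P(V)_+)^\vee\otimes b_\Gamma(E_n).
\]
It is an underlying equivalence between Borel complete spectra, so it is an equivalence. Applying $\Phi^\Gamma$ gives $\tau_\Gamma(E_n)=0$. Thus $\Gamma$ is abelian.

For a quotient $\Gamma\to\Gamma'$, the Borel completion map $\infl b_{\Gamma'}(E_n)\to b_\Gamma(E_n)$ makes $\tau_\Gamma(E_n)$ an algebra over $\tau_{\Gamma'}(E_n)$. So $F(m)\otimes\tau_{\Gamma'}(E_n)\ne0$ for every quotient $\Gamma'$. If the prime $q$ is invertible in $E_n$, then $\tau_{C_q}(E_n)=E_n^{tC_q}=0$. Hence $A:=\pi_0\Gamma$ is a $p$-group, and it is trivial if $n=0$.

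Suppose that $n\ge1$ and that $A$ has rank greater than $n-m$. By Lemma~\ref{lem:image}, the elements $u_0,\dots,u_{m-1}$ generate the unit ideal of $S_A$. They act nilpotently on $E_*F(m)$, so the $S_A$-module $\pi_*(F(m)\otimes\tau_A(E))$ vanishes after inverting any one of them. It is therefore zero, a contradiction.
\end{proof}

\begin{Prop}
Property \ref{it:vanishing} holds.
\end{Prop}

\begin{proof}
Put $N:=N_G(K)$ and $W:=N/K$, and regard $EW$ as an $N$-space. The stabilizer of a point $[g,w]\in G\times_NEW$ is $gKg^{-1}$. This contains $K$ only if it equals $K$, that is, only if $g\in N$. So $(G\times_NEW)^K=EW$ is contractible, and the hypothesis on $R$ gives
\[
R\simeq[(G\times_NEW)_+,R]\simeq\coind_N^GR_1,\qquad\text{where } R_1:=[EW_+,\res^G_NR].
\]
By \ref{it:coind}, applied to $F(m)\otimes R_1$, there is a conjugate $H'\le N$ of $H$ such that $F(m)\otimes\Phi^{H'}R_1\ne0$.

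If $L\le N$ does not contain $K$, then $G\times_N(N/L\times EW)$ has no $K$-fixed points, so $\pi_*^LR_1=0$ by the hypothesis on $R$. Thus $R_1$ is local for the finite localization $\phigeom{K}\colon\Sp^N\to\Sp^W$. In particular $K\le H'$. The local objects are equivalent to $\Sp^W$ as a symmetric monoidal category. Since $R_1\simeq[EW_+,R_1]$, the $W$-spectrum $R_2:=\phigeom{K}R_1$ is Borel complete. It is a commutative algebra over $\triv_W(E_n)$, and hence over the Borel completion $b_W(E_n)$. It follows that $\Phi^{H'}R_1\cong\Phi^{H'/K}R_2$ is an algebra over $\tau_{H'/K}(E_n)$, so
\[
F(m)\otimes\tau_{H'/K}(E_n)\ne0.
\]
By Proposition~\ref{prop:borel-vanishing}, $H'/K$ is abelian and $\pi_0(H'/K)$ is a $p$-group of rank at most $n-m$. Conjugating $H'$ back to $H$ completes the proof.
\end{proof}

\end{document}
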